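\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ra}{\rightarrow}

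\begin{document}

\title[Polynomial patterns over Noetherian rings]{A polynomial Szemer\'edi theorem for Noetherian rings and approximate lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a family of polynomial maps between locally compact abelian groups is multiply recurrent, along a syndetic subset of any cut-and-project set, as soon as it satisfies an ascending chain condition. This yields the polynomial Szemer\'edi theorem, with syndetic returns, over every countable commutative Noetherian ring, and a counting theorem for finite rings of arbitrary characteristic. It also confirms a conjecture of Bj\"orklund and Fish on approximate rings under a Noetherian hypothesis. Without any hypothesis their conjecture contains a form of the density polynomial Hales--Jewett problem, which we do not solve.
\end{abstract}

\maketitle

\section{Introduction}

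\subsection{The polynomial Szemer\'edi theorem and the aim of the paper}

Suppose that $P_o\subset\bZ$ has positive upper density and that $p_1,\ldots,p_r\in\bZ[x]$ vanish at $0$. Bergelson and Leibman \cite{BL1} found in $P_o$ a configuration
\begin{equation}\label{pattern}
\lambda_o+\{0,p_1(\lambda),\ldots,p_r(\lambda)\}
\end{equation}
with $\lambda\neq0$. Bergelson and McCutcheon \cite{BM1} showed that the possible $\lambda$ form a syndetic set. Bj\"orklund and Fish \cite{BF} studied what happens when $\bZ$ is replaced by an approximate ring, such as $\{m+n\sqrt2:|m-n\sqrt2|\le1\}\subset\bR$. They settled the case of linear patterns and made the following prediction. The terminology is recalled in Subsection \ref{subsec:frame}.

\begin{conjecture}[{\cite[Conjecture 1.2]{BF}}]
Let $\Lambda$ be a multiplicatively closed cut-and-project set in a locally compact second countable ring $R$, and let $P_o\subset\Lambda$ have positive upper Banach density. Let $p_i(x)=\sum_{j=1}^d a_{ij}x^j$, with $a_{ij}\in R$, satisfy $p_i(\Lambda)\subset\Lambda^q$ for some $q$ and all $i\le r$. Then the $\lambda\in\Lambda$ for which $P_o$ contains a configuration \eqref{pattern} form a syndetic subset of $\Lambda$.
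\end{conjecture}

There are two obstacles. First, $\Lambda$ is not a group. Second, the derivatives $x\mapsto p_i(x+h)-p_i(x)-p_i(h)$ usually generate an infinitely generated group, so that the IP methods of \cite{BM2,McC,ZK1} do not apply. The second obstacle is present even when $\Lambda=R$ is discrete. Our aim is to show that a single chain condition removes both.

\subsection{Two consequences for ordinary rings}

\begin{theorem}\label{Thm_Noeth}
Let $R$ be a countable commutative Noetherian ring, let $P_o\subset R$ have positive upper Banach density, and let $p_1,\ldots,p_r\in R[x]$ vanish at $0$. Then the set of $\lambda\in R$ for which $P_o$ contains a configuration \eqref{pattern} is syndetic in $R$.
\end{theorem}

To our knowledge this is new already for $R=\bZ[t]$ and $R=(\bZ/4\bZ)[t]$. Over integral domains, Bergelson, Leibman and McCutcheon \cite{BLM} obtain a configuration with $\lambda\ne0$. For $\bZ[t]$, neither their theorem nor \cite{BL1,BM2} guarantees one with $\lambda\notin2\bZ[t]$.

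Our bounds are uniform, and so they pass to finite rings.

\begin{theorem}\label{Thm_Finite}
Given $n,d,r\ge1$ and $\delta>0$, there is $c>0$ with the following property. Let $R$ be a finite commutative ring generated by $n$ elements, and let $M$ be a finite $R$-module. Let $p_1,\ldots,p_r$ be polynomials of degree at most $d$ with coefficients in $M$ and without constant term. If $P_o\subset M$ and $|P_o|\ge\delta|M|$, then $P_o$ contains \eqref{pattern} for at least $c|M||R|$ pairs $(\lambda_o,\lambda)\in M\times R$.
\end{theorem}

Bergelson and Best \cite{BB} count such configurations asymptotically, when the polynomials are independent and the characteristic has no small prime factor. Theorem \ref{Thm_Finite} only gives a lower bound, but it needs neither assumption.

\subsection{General framework}\label{subsec:frame}

Let $G$ and $G^*$ be locally compact second countable (lcsc) abelian groups. Let $\Gamma<G\times G^*$ be a lattice whose projection to $G$ is injective and whose projection to $G^*$ is dense. We regard $\Gamma$ as a subgroup of $G$, write $\gamma^*$ for the second coordinate of $\gamma$, and put
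\[
\Lambda_W=\{\gamma\in\Gamma:\gamma^*\in W\},\qquad W\subset G^*.
\]
As in \cite{BF}, a \emph{cut-and-project set} is a set $\Lambda=\Lambda_W$ where $W$ is a bounded symmetric identity neighbourhood. A countable discrete group is an example, with $G^*$ trivial. We write $\Lambda^q$ for the $q$-fold sumset. A subset of $\Lambda$ is \emph{syndetic} if finitely many of its translates cover $\Lambda$. The \emph{upper Banach density} $d^*(P)$ is the supremum of $\varlimsup_n|P\cap F_n|/m_G(F_n)$ over strong F\o lner sequences $(F_n)$ in $G$; see \cite[Section 2]{BF}.

A map between abelian groups is \emph{polynomial of degree at most $d$} if any $d+1$ difference operators annihilate it.

\begin{definition}
Let $\bp=(p_1,\ldots,p_r)$ be polynomial maps $G\ra H$ vanishing at $0$, and let $D$ be a subgroup of $G$. Denote by $\cP_k$ the group generated by the maps
\[
(g_1,\ldots,g_k)\mapsto p_i(h+n_1g_1+\cdots+n_kg_k)-p_i(h),
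\]
where $i\le r$, $h\in D$ and $n_1,\ldots,n_k\in\bZ$. A \emph{$\bp$-subgroup} of $H$ is a subgroup generated by a union of sets $q(D^k)$, with $k\ge1$ and $q\in\cP_k$. We call $\bp$ \emph{Noetherian over $D$} if every ascending chain of $\bp$-subgroups is eventually constant.
\end{definition}

Homomorphisms always form a Noetherian family, since a $\bp$-subgroup $L$ is then determined by the group of $n\in\bZ^r$ with $(\sum_in_ip_i)(D)\subset L$.

Nonlinear examples come from rings. We call a commutative unital ring $A$ \emph{power-finite} if, for each $j\ge1$, it is a finite module over the subring $A_j$ generated by the $j$-th powers.

\begin{remark}\label{Rmk_pf}
Finitely generated rings are power-finite, because their generators are integral over $A_j$. So are $\bQ$-algebras, because $j!A\subset A_j$. So is every local field $A$ of characteristic $\ell>0$: by Hensel's lemma, $A_j$ contains all $\ell^a$-th powers, where $\ell^a$ exactly divides $j$. The property passes to quotients, localizations and finite products.
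\end{remark}

\subsection{Main combinatorial results}

\begin{theorem}\label{Thm_MainComb}
Let $\Lambda\subset G$ be a cut-and-project set. Let $p_1,\ldots,p_r:G\ra G$ be continuous polynomial maps vanishing at $0$, which are Noetherian over a subgroup containing $\Lambda$ and satisfy $p_i(\Lambda)\subset\Lambda^q$ for some $q$. If $P_o\subset\Lambda$ has positive upper Banach density, then for some $c>0$ the set
\begin{equation}\label{defS}
\Big\{\lambda\in\Lambda:d^*\Big(P_o\cap\bigcap_{i=1}^r(P_o-p_i(\lambda))\Big)\ge c\Big\}
\end{equation}
is syndetic in $\Lambda$.
\end{theorem}

For homomorphisms this is the main theorem of \cite{BF} in the case of cut-and-project sets. For rings we obtain the following.

\begin{theorem}\label{Thm_Rings}
The Conjecture holds, with the stronger conclusion that \eqref{defS} is syndetic for some $c>0$, in each of the following cases.
\begin{enumerate}[(a)]
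\item $\Lambda$ lies in a subring $D\subset R$ which is a module-finite algebra over a power-finite Noetherian ring.
\item $R$ is discrete and is an algebra over a commutative Noetherian ring $A$, and $R/IR$ is finite for every ideal $I\subset A$ of finite index.
\end{enumerate}
\end{theorem}

Neither $D$ nor $R$ has to be commutative or unital. Case (a) applies whenever the ring generated by $\Lambda$ is commutative and finitely generated. It applies to $\bQ\cap[-1,1]$ in the finite adeles. With $D=R$, it applies to all finite-dimensional algebras over local fields, and to mixed examples such as $\bR\times\bZ[t]$. Case (b) contains Theorem \ref{Thm_Noeth}.

\subsection{Main dynamical results}

An \emph{$H$-system} is a standard probability space $(X,\mu)$ with a measurable, measure-preserving action of $H$. We write $T^tf(x)=f(t.x)$ and $T^{-t}B=\{x:t.x\in B\}$, and we put
\[
a_B(\lambda)=\mu\Big(B\cap\bigcap_{i=1}^rT^{-p_i(\lambda)}B\Big).
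\]

\begin{theorem}[Multiple recurrence for Noetherian families]\label{Thm_MainErg}
Let $G$ and $H$ be lcsc abelian groups and let $\Lambda\subset G$ be a cut-and-project set. Let $p_1,\ldots,p_r:G\ra H$ be continuous polynomial maps vanishing at $0$, which are Noetherian over a subgroup $D\supset\Lambda$. Then for every $H$-system and every set $B$ of positive measure, there is $c>0$ such that $\{\lambda\in\Lambda:a_B(\lambda)\ge c\}$ is syndetic in $\Lambda$.
\end{theorem}

In the discrete case we can go beyond the chain condition. A map $p:N\ra M$ of $A$-modules is \emph{$A$-polynomial of degree at most $d$} if, for all $g_1,\ldots,g_n\in N$, the map $s\mapsto p(s_1g_1+\cdots+s_ng_n)$ on $A^n$ is given by a polynomial of degree at most $d$ with coefficients in $M$.

\begin{theorem}\label{Thm_Uniform}
Let $A$ be a commutative Noetherian ring. Let $N$ be a countable $A$-module such that $N/IN$ is finite for every ideal $I$ of finite index. Given $d,r\ge1$ and $\delta>0$, there is $c>0$ such that
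\[
\lim_{n\ra\infty}\frac1{|F_n|}\sum_{\lambda\in F_n}a_B(\lambda)\ge c
\]
for every countable $A$-module $M$, all $A$-polynomial maps $p_1,\ldots,p_r:N\ra M$ of degree at most $d$ vanishing at $0$, every set $B$ of measure at least $\delta$ in an $M$-system, and every F\o lner sequence $(F_n)$ in $N$.
\end{theorem}

\subsection{Relation to earlier work}

We prove Theorem \ref{Thm_MainErg} by climbing a tower of primitive extensions, following Furstenberg and Katznelson \cite{FK}. The mixing step is a version of Bergelson's PET induction \cite{B}. The use of several parameters and of the polynomial Hales--Jewett theorem in the compact step comes from Bergelson and McCutcheon \cite{BM2}. In \cite{BL1,BM2,McC,ZK1}, primitive extensions exist because certain groups are finitely generated. In \cite{BLM}, they exist because certain vector spaces have finite dimension. For rings of integers see also \cite{BR}.

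Three points are new here.
\begin{enumerate}[(1)]
\item The chain condition alone is enough, even when the parameter runs over a cut-and-project set. No splitting of the acting group and no equidistribution theorem for polynomials is needed.
\item The chain condition holds over power-finite Noetherian rings, because the relevant sets of polynomials are modules over the ring generated by the dilations $x\mapsto cx$.
\item An induction on ideals reduces every Noetherian ring to $\bZ[t]$. For rings containing a field, \cite{BLM} could replace Theorem \ref{Thm_MainErg} in this reduction.
\end{enumerate}

\subsection{What remains of the conjecture}

Let $V$ be an $\bF_2$-vector space of countably infinite dimension, and let $\Lambda=R=V\oplus V^{\otimes2}\oplus\cdots\oplus V^{\otimes d}$ be the truncated tensor algebra. If $\lambda$ has first component $v$, then $\lambda^d=v^{\otimes d}$, and a syndetic set contains elements with $v\ne0$. The Conjecture therefore predicts that every subset of $V^{\otimes d}$ of positive density has two elements which differ by $v^{\otimes d}$, for some $v\neq0$. This is the symmetric-difference form of the density polynomial Hales--Jewett conjecture; see Zelada \cite{Z}. For $d\ge2$ the family $(x^d)$ is not Noetherian over $R$, and our method does not reach it.

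\subsection{Organization of the paper}

Section \ref{sec:prel} collects facts about means, relatively compact functions and colourings. Section \ref{sec:mix} constructs primitive factors and proves their mixing property. Theorem \ref{Thm_MainErg} is proved in Section \ref{sec:erg}. In Section \ref{sec:rings} we verify the chain condition for rings and prove Theorem \ref{Thm_Uniform}. The combinatorial statements are derived in Section \ref{sec:comb}.

\section{Preliminaries}\label{sec:prel}

\subsection{Means on cut-and-project sets}

The letters $U,V,W$ denote bounded identity neighbourhoods in $G^*$. Each $\Lambda_W$ is uniformly discrete and relatively dense in $G$, and is covered by finitely many $\Gamma$-translates of any $\Lambda_U$.

A \emph{mean} on $\Gamma$ is a nonzero, positive, translation-invariant linear functional $\fm$ on the space of bounded functions on $\Gamma$ that vanish outside some $\Lambda_W$. By the covering property, $0<\fm(\Lambda_W)<\infty$ for all $W$. A bounded function $\varphi$ on $\Gamma$ is \emph{null} if $\fm(|\varphi|1_{\Lambda_W})=0$ for all $W$. A set is null if its indicator is.

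Everything in this subsection applies equally to the lattice $\Gamma^k<G^k\times(G^*)^k$. A mean $\fm$ on $\Gamma$ gives a mean $\fm^{\otimes m}$ on $\Gamma^m$, in which $g_m$ is integrated first and $g_1$ last. For nonempty $\alpha\subset\{1,\ldots,m\}$, put $g_\alpha=\sum_{l\in\alpha}g_l$. If $\varphi\ge0$ lies in the domain of $\fm$, then
\begin{equation}\label{push}
\fm^{\otimes m}\Big(\varphi(g_\alpha)\prod_{l=1}^m1_{\Lambda_V}(g_l)\Big)\le\fm(\Lambda_V)^{m-1}\,\fm(\varphi).
\end{equation}
To see this, drop the factor $1_{\Lambda_V}(g_l)$ with $l=\max\alpha$ and use invariance in $g_l$.

\begin{lemma}\label{Lemma_synd}
Let $\varphi:\Lambda_W\ra[0,1]$ satisfy $\fm(\varphi)>0$ for every mean $\fm$. Then $\{\varphi\ge c\}$ is relatively dense in $G$ for some $c>0$. Moreover, every relatively dense subset of $\Lambda_W$ is syndetic in $\Lambda_W$.
\end{lemma}

\begin{proof}
We argue as in \cite[Section 2]{BF}. If the first claim fails, the terms of a van Hove sequence $(F_n)$ in $G$ can be translated so that $\varphi<1/n$ on $F_n\cap\Lambda_W$. An ultrafilter limit of the functionals $\psi\mapsto m_G(F_n)^{-1}\sum_{\gamma\in\Gamma\cap F_n}\psi(\gamma)$ is then a mean which vanishes on $\varphi$.

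If $S\subset\Lambda_W$ and $S+Q=G$ with $Q$ compact, then $\Lambda_W\subset S+(Q\cap\Lambda_{W-W})$, and $Q\cap\Lambda_{W-W}$ is finite.
\end{proof}

In the next three lemmas a mean $\fm$ is fixed.

\begin{lemma}\label{Lemma_coset}
If a subgroup $K<\Gamma$ has a coset which is not null, then $K$ is relatively dense in $G$.
\end{lemma}

\begin{proof}
Let $E\subset\Lambda_W$ lie in one coset of $K$ and satisfy $\fm(E)>0$. If $h_1,\ldots,h_n\in\Lambda_W$ lie in different cosets, then the sets $E+h_a$ are disjoint subsets of $\Lambda_{W+W}$. Hence $n$ is bounded, and finitely many cosets of $K$ cover $\Lambda_W$.
\end{proof}

\begin{lemma}[van der Corput]\label{Lemma_vdC}
Let $(u_g)_{g\in\Gamma}$ be a bounded family in a Hilbert space, vanishing outside $\Lambda_W$. Suppose that for all $\eps>0$ and $n\ge1$ there are $h_1,\ldots,h_n\in\Lambda_W$ with
\[
\fm_g\big(|\langle u_{g+h_a},u_{g+h_b}\rangle|\big)\le\eps\quad\text{for all }a\ne b.
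\]
Then $\fm_g(\langle u_g,\zeta\rangle)=0$ for every vector $\zeta$. The hypothesis holds if, for each $\eps>0$, the set of $h$ with $\fm_g(|\langle u_{g+h},u_g\rangle|)>\eps$ is null.
\end{lemma}

\begin{proof}
By invariance we may replace $u_g$ by $\frac1n\sum_au_{g+h_a}$, which vanishes outside $\Lambda_{W-W}$. The Cauchy--Schwarz inequality gives
\[
|\fm_g(\langle u_g,\zeta\rangle)|^2\le\|\zeta\|^2\,\fm(\Lambda_{W-W})\Big(\eps+\frac1n\fm_g(\|u_g\|^2)\Big).
\]
For the last claim, choose the $h_a$ one at a time. This is possible since $\Lambda_W$ is not covered by finitely many translates of a null set.
\end{proof}

\begin{lemma}\label{Lemma_Wiener}
Let $\rho$ be a continuous unitary representation of $G$ without eigenvectors. Then $g\mapsto\langle\rho(g)\xi,\zeta\rangle$ is null on $\Gamma$ for all vectors $\xi$ and $\zeta$.
\end{lemma}

\begin{proof}
Put $E_\eps=\{g\in G:|\langle\rho(g)\xi,\xi\rangle|>\eps\}$. By Wiener's theorem, $E_{\eps/2}$ has density zero along every F\o lner sequence in $G$. It contains $E_\eps+O$ for some identity neighbourhood $O$. Thus finitely many translates of $E_\eps$ cannot cover the relatively dense set $\Lambda_W$, for otherwise finitely many translates of $E_{\eps/2}$ would cover $G$.

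We can therefore pick $h_1,h_2,\ldots\in\Lambda_W$ whose differences avoid $E_\eps$. Now apply Lemma \ref{Lemma_vdC} to $u_g=1_{\Lambda_W}(g)c_g\rho(g)\xi$, where $|c_g|=1$ and $c_g\langle\rho(g)\xi,\zeta\rangle\ge0$.
\end{proof}

\subsection{Relatively compact functions}

Let $X$ be an $H$-system and let $Y$ be a \emph{factor}, that is, an invariant sub-$\sigma$-algebra. We write $\bE_Y$ for the conditional expectation and $\mu_x$ for the conditional measure at $x$. We put $\|f\|_Y=(\bE_Y|f|^2)^{1/2}$, which is a function on $X$.

The group $H$ acts strongly continuously on $L^2(X)$, and hence diagonally on $L^2$ of the relatively independent product $X\times_YX$. For $K\in L^2(X\times_YX)$ and $\varphi\in L^\infty(X)$, let
\[
(K*\varphi)(x)=\int K(x,x')\varphi(x')\,d\mu_x(x').
\]
Then $T^t(K*\varphi)=T^tK*T^t\varphi$ and $\|K*\varphi\|_Y\le\|K\|_Y\|\varphi\|_\infty$.

For a finite list $\Phi=(\varphi_1,\ldots,\varphi_n)$ in $L^\infty(X)$, set
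\[
[\Phi]=\Big\{\sum_jc_j\varphi_j:c_j\in L^\infty(Y),\ |c_j|\le1\Big\}.
\]
A subset of $L^2(X)$ is \emph{precompact over $Y$} if, for every $\eps>0$, it lies within $L^2$-distance $\eps$ of some $[\Phi]$. If two such sets are bounded in $L^\infty$, then the set of their products is again precompact over $Y$: approximate one factor, and then the other.

Given a subgroup $L<H$, we call $f$ \emph{$L$-compact} if $\{T^tf:t\in L\}$ is precompact over $Y$. The next lemma is part of the Furstenberg--Zimmer theory \cite{F,FK,Zi}. We include the proof since $L$ is arbitrary.

\begin{lemma}\label{Lemma_compact}
Let $L$ and $L'$ be subgroups of $H$.
\begin{enumerate}[(i)]
\item If $K\in L^2(X\times_YX)$ is an eigenfunction of $L$, then every $K*\varphi$ is $L$-compact. The functions $K*\varphi$ with $K$ bounded and $L$-invariant span a dense subspace of the $L$-compact functions.
\item The $L$-compact functions form the space $L^2(Z_L)$ of a factor $Z_L\supset Y$.
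\item $Z_L\cap Z_{L'}=Z_{L+L'}$. If $L'\subset\overline L+C$ with $C$ compact, then $Z_L\subset Z_{L'}$.
\item Let $f\in L^2(Z_L)$ and $\eps>0$. There are $E\in Y$ with $\mu(E)>1-\eps$ and $\varphi_1,\ldots,\varphi_n\in L^\infty(X)$ such that, for every $t\in L$,
\[
\min_j\|T^tf-\varphi_j\|_Y<\eps\quad\text{almost everywhere on }E\cap T^{-t}E.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The $L$-compact functions form a closed subspace which contains the constants. It is stable under $H$, under conjugation, and under multiplication by $L^\infty(Y)$.

(i) Approximate $K$ in $L^2$ by $K'=\sum_ju_j\otimes v_j$ with $u_j,v_j$ bounded. The functions $K'*\psi=\sum_j\bE_Y(v_j\psi)u_j$ with $\|\psi\|_\infty\le\|\varphi\|_\infty$ all lie in a single $[\Phi]$. Since $T^t(K*\varphi)$ is a unimodular multiple of $K*T^t\varphi$ for $t\in L$, the first claim follows.

Now let $f$ be $L$-compact and orthogonal to all $K*\varphi$ with $K$ bounded and $L$-invariant. We show that $f=0$. Both properties survive multiplication by $L^\infty(Y)$, so we may assume that $\|f\|_Y$ is bounded. Then $F=f\otimes\overline f$ lies in $L^2$ and is orthogonal to the $L$-invariant functions. By the mean ergodic theorem, $0$ lies in the closed convex hull of the $L$-orbit of $F$.

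Choose $\Phi$ so that the $L$-orbit of $f$ is within $\eps$ of $[\Phi]$. Some $t\in L$ makes
\[
\sum_j\|\bE_Y(\overline{\varphi_j}\,T^tf)\|_2^2=\sum_j\langle T^tF,\varphi_j\otimes\overline{\varphi_j}\rangle
\]
as small as we wish. As $\|f\|_2^2=\|T^tf\|_2^2\le\eps\|f\|_2+\sum_j\|\bE_Y(\overline{\varphi_j}\,T^tf)\|_1$, we get $\|f\|_2\le\eps$.

(ii) The bounded $L$-compact functions form an invariant unital $*$-algebra containing $L^\infty(Y)$. By (i) it is dense in the space of all $L$-compact functions.

(iii) Let $f\in L^2(Z_L\cap Z_{L'})$, and let its $L$-orbit be within $\eps$ of $[\Phi]$. Taking conditional expectations, we may assume that the members of $\Phi$ are $L'$-compact. The union of the $L'$-translates of $[\Phi]$ is then precompact over $Y$, so $f$ is $(L+L')$-compact. The reverse inclusion is clear. The second claim holds since $Z_L=Z_{\overline L}$ and $\{T^tf:t\in C\}$ is compact in norm.

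(iv) By (i), choose $f'=\sum_aK_a*\psi_a$ close to $f$, with $K_a$ invariant under $L$. Then choose finite sums of bounded tensors $K_a'$ close to $K_a$. We can arrange that the set
\[
E=\Big\{\|f-f'\|_Y<\eps/3\Big\}\cap\Big\{\sum_a\|K_a-K_a'\|_Y\|\psi_a\|_\infty<\eps/3\Big\}
\]
has measure greater than $1-\eps$. On $E\cap T^{-t}E$ we have $\|T^tf-\sum_aK_a'*T^t\psi_a\|_Y<2\eps/3$. The sum lies in a set $[\Phi]$ which does not depend on $t$. It remains to round its coefficients to a fine finite net in the unit disc.
\end{proof}

\subsection{The colouring theorem}

We use the polynomial Hales--Jewett theorem of Bergelson and Leibman in the following form.

\begin{theorem}[\cite{BL2}]\label{Thm_PHJ}
Let $\pi_1,\ldots,\pi_s:P\ra P'$ be polynomial maps of abelian groups which vanish at $0$. Let $e_1,e_2,\ldots\in P$ and $n\ge1$. Then there are $m\ge1$ and a finite set $\Omega\subset P'$ with the following property. For every $n$-colouring of $\Omega$, there are $v\in P'$ and a nonempty $\alpha\subset\{1,\ldots,m\}$ such that the points $v+\pi_j(e_\alpha)$, $j\le s$, lie in $\Omega$ and have the same colour.
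\end{theorem}

This follows from the set-polynomial form of that theorem, because $\pi_j(e_\alpha)$ can be written as a sum, over the tuples in $\alpha^d$, of terms which do not depend on $\alpha$. Here $d$ bounds the degrees.

\section{Primitive factors and relative mixing}\label{sec:mix}

In this section and the next, the data are those of Theorem \ref{Thm_MainErg}, and $d$ bounds the degrees of the $p_i$. By Lemma \ref{Lemma_synd}, it is enough to find a relatively dense set of good $\lambda\in\Lambda$. This allows two reductions.

Choose an open symmetric $U$ with $\Lambda_U\subset\Lambda$, and replace $G^*$ by the open subgroup generated by $U$. The new lattice is generated by $\Lambda_U$, so it lies in $D$. Next, replace $G$ by its cocompact subgroup $\overline D$. From now on,
\[
\Gamma\subset D\quad\text{and}\quad D\text{ is dense in }G.
\]

The groups $\cP_k$ are stable under integer linear substitutions of the variables. Moreover, $D^k$ acts on $\cP_k$ by
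\[
q^h(g)=q(g+h)-q(h).
\]

\subsection{Choice of the factor}

Let $Y$ be a proper factor of an $H$-system $X$. Since $Z_{\{0\}}=X$, the chain condition provides a $\bp$-subgroup $L$ which is maximal subject to $Z_L\ne Y$. We call $Z=Z_L$ a \emph{primitive factor over $Y$}, and we regard it as a system in its own right. All functions in $L^2(Z)$ are $L$-compact.

For $q,q'\in\cP_k$, write $q\equiv q'$ if $(q-q')(D^k)\subset L$. Let $\deg q$ be the degree of the induced map $D^k\ra H/L$. Thus $\deg q\ge1$ when $q\not\equiv0$. By maximality and Lemma \ref{Lemma_compact}(iii), we have the following.
\begin{itemize}
\item[(P)] If $q\not\equiv0$, then every function in $L^2(Z)$ which is compact for the group generated by $q(D^k)$ is $Y$-measurable.
\end{itemize}

Fix $k\ge1$ and a mean $\fm$ on $\Gamma^k$. Given $q_0,\ldots,q_s\in\cP_k$ and $f_0,\ldots,f_s\in L^\infty(Z)$, put
\[
\Delta_g(f_0,\ldots,f_s)=\Big\|\bE_Y\Big(\prod_{i=0}^sT^{q_i(g)}f_i\Big)-\prod_{i=0}^sT^{q_i(g)}\bE_Yf_i\Big\|_1,\qquad g\in\Gamma^k.
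\]

\begin{proposition}\label{Prop_mix}
Suppose that $q_i\not\equiv q_j$ for $i\ne j$. Let $\cF_0,\ldots,\cF_s$ be bounded subsets of $L^\infty(Z)$ which are precompact over $Y$. Then the function
\[
g\mapsto\sup\{\Delta_g(f_0,\ldots,f_s):f_i\in\cF_i\text{ for all }i\}
\]
is null.
\end{proposition}

The proof needs one lemma about nonlinear polynomials and one about linear polynomials.

\begin{lemma}\label{Lemma_stab}
Let $q,q'\in\cP_k$ with $\deg q\ge2$. Then $\{h\in\Gamma^k:q^h\equiv q'\}$ is null.
\end{lemma}

\begin{proof}
This set is empty or a coset of the subgroup $K=\{h\in\Gamma^k:q^h\equiv q\}$. Suppose that it is not null. Then $G^k/\overline K$ is compact, by Lemma \ref{Lemma_coset}. Consider
\[
\beta(h,g)=q(h+g)-q(h)-q(g),
\]
which is an element of $\cP_{2k}$. By continuity and the density of $D$, we have $\beta(h',g)\in\overline L$ for all $h'\in\overline K$ and $g\in G^k$. Since $\beta$ is symmetric and
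\[
\beta(h+h',g)-\beta(h,g)=\beta(h',h+g)-\beta(h',h),
\]
the map $\beta$ is $\overline K$-periodic modulo $\overline L$ in both variables. Its image in $H/\overline L$ is therefore compact.

The closed subgroup generated by this image is compactly generated, so it has the form $\bR^a\times\bZ^b\times C$ with $C$ compact. A bounded polynomial map into $\bR^a\times\bZ^b$ is constant, as one sees by restricting it to cyclic subgroups. Since $\beta(0,0)=0$, the image lies in $C$.

Let $L'$ be the $\bp$-subgroup generated by $L$ and $\beta(D^{2k})$. Lemma \ref{Lemma_compact}(iii) now gives $Z_{L'}=Z_L\ne Y$, so $L'=L$ by maximality. This means that $\deg q\le1$, a contradiction.
\end{proof}

\begin{lemma}\label{Lemma_lin}
Let $q\in\cP_k$ with $\deg q=1$, and let $f,f'\in L^\infty(Z)$ with $\bE_Yf=0$. Then
\[
\eta(g)=\sup_{t\in L}\big\|\bE_Y\big(f'\,T^{q(g)+t}f\big)\big\|_1
\]
is a null function on $\Gamma^k$.
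\end{lemma}

\begin{proof}
Let $\cH$ be the space of $L$-invariant $K\in L^2(Z\times_YZ)$ whose conditional integral in the first variable vanishes. The group $\overline L$ acts trivially on $\cH$, and $q$ is additive modulo $\overline L$ on $G^k$. Hence $\rho(g)=T^{q(g)}$ is a continuous unitary representation of $G^k$ on $\cH$.

This representation has no eigenvectors. Indeed, if $K$ were one, then each $K*\varphi$ would be $Y$-measurable, by Lemma \ref{Lemma_compact}(i) and (P). As $\bE_Y(K*\varphi)=0$, we would get $K*\varphi=0$ for all $\varphi$, and so $K=0$.

By Lemma \ref{Lemma_compact}(i), $f$ is an $L^2$-limit of finite sums of functions $K*\varphi$ with $K$ bounded and $L$-invariant. Subtracting conditional expectations, we may take $K\in\cH$. It is thus enough to treat $f=K*\varphi$, with $K\in\cH$ bounded and $\|\varphi\|_\infty\le1$. The kernel
\[
Q(x,x'')=\int K(x,x')\overline{K(x'',x')}\,d\mu_x(x')
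\]
also lies in $\cH$. For $t\in L$ we have $T^{q(g)+t}f=(\rho(g)K)*\psi$ with $\|\psi\|_\infty\le1$. By the Cauchy--Schwarz inequality,
\[
\eta(g)^2\le\int\Big|\int f'(x)\,(\rho(g)K)(x,x')\,d\mu_{x'}(x)\Big|^2d\mu(x')=\langle\rho(g)Q,\overline{f'}\otimes f'\rangle.
\]
The right-hand side is unchanged if $\overline{f'}\otimes f'$ is projected to $\cH$. It is therefore null by Lemma \ref{Lemma_Wiener}.
\end{proof}

\subsection{Proof of Proposition \ref{Prop_mix}}

We first note that, for given $q_0,\ldots,q_s$, it suffices to treat singletons $\cF_i$. The expression inside the norm in $\Delta_g$ is additive in each $f_i$. Multiplying $f_i$ by $c\in L^\infty(Y)$ multiplies it by $T^{q_i(g)}c$. Also,
\[
\Delta_g\le2\|f_i\|_2\prod_{j\ne i}\|f_j\|_\infty.
\]
So if $\cF_i$ is within $\eps$ of $[\Phi]$, where we may take $\Phi$ in $L^\infty(Z)$, then the supremum over $\cF_i$ is at most a fixed multiple of $\eps$ plus a sum over the members of $\Phi$. We use this for one index at a time.

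Subtracting the same polynomial from all the $q_i$ does not change $\Delta_g$, so we assume that $q_0=0$. Call two polynomials of degree $e\geq1$ equivalent if their difference has smaller degree. The \emph{weight} of the family is $(w_d,\ldots,w_1)$, where $w_e$ is the number of equivalence classes of degree $e$ among $q_1,\ldots,q_s$. We argue by induction on the weight, in the lexicographic order. If the weight is zero, then $s=0$ and $\Delta_g=0$.

Let $s\ge1$, and let $q_1$ have the least degree among $q_1,\ldots,q_s$. Split each $f_i$ with $i\ge1$ into $\bE_Yf_i$ and $f_i-\bE_Yf_i$. When $f_1,\ldots,f_s$ are all $Y$-measurable, $\Delta_g$ vanishes. We may therefore assume that $\bE_Yf_j=0$ for some $j\ge1$, and that $\|f_i\|_\infty\le1$ for all $i$.

Fix a bounded identity neighbourhood $W\subset(G^*)^k$ and put
\[
u_g=1_{\Lambda_W}(g)\,c_g\prod_{i=1}^sT^{q_i(g)}f_i.
\]
Here $c_g$ is a unimodular $Y$-measurable function, chosen so that $\langle u_g,\overline{f_0}\rangle=1_{\Lambda_W}(g)\Delta_g$. We shall verify the last condition in Lemma \ref{Lemma_vdC}.

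For $g,h\in\Gamma^k$ we have $|\langle u_{g+h},u_g\rangle|\le1_{\Lambda_W}(g)\|\bE_Y\Pi_{g,h}\|_1$, where
\begin{align*}
\Pi_{g,h}={}&\prod_{\deg q_i\ge2}T^{q_i^h(g)}\big(T^{q_i(h)}f_i\big)\cdot T^{q_i(g)}\overline{f_i}\\
&\times\prod_{\deg q_i=1}T^{q_i(g)}\big(\overline{f_i}\cdot T^{q_i(h)+t_i}f_i\big).
\end{align*}
The elements $t_i=q_i(g+h)-q_i(g)-q_i(h)$ in the second product lie in $L$. Hence, for fixed $h$, each function in brackets ranges over a bounded set which is precompact over $Y$.

The polynomials occurring in $\Pi_{g,h}$ are the $q_i$ with $i\ge1$ and the $q_i^h$ with $\deg q_i\ge2$. Note that $q_i^h\equiv q_{i'}^h$ implies $q_i\equiv q_{i'}$. By Lemma \ref{Lemma_stab}, these polynomials are therefore pairwise incongruent for all $h$ outside a null set.

Subtract $q_1$ from all of them. Since $q_i^h$ is equivalent to $q_i$, the numbers $w_e$ with $e>\deg q_1$ are unchanged, while $w_{\deg q_1}$ drops by one. So the induction hypothesis applies. Up to a null function of $g$, we may replace each function in $\bE_Y\Pi_{g,h}$ by its conditional expectation.

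If $\deg q_j\ge2$, one of the resulting factors is zero. If $\deg q_j=1$, one of them has $L^1$-norm at most
\[
\eta(h)=\sup_{t\in L}\|\bE_Y(\overline{f_j}\,T^{q_j(h)+t}f_j)\|_1,
\]
and $\eta$ is null by Lemma \ref{Lemma_lin}. All other factors are bounded by $1$. In both cases, for every $\eps>0$, the set of $h$ with $\fm_g(|\langle u_{g+h},u_g\rangle|)>\eps$ is null. Lemma \ref{Lemma_vdC} gives $\fm_g(1_{\Lambda_W}(g)\Delta_g)=0$, which completes the induction. \qed

\section{Proof of Theorem \ref{Thm_MainErg}}\label{sec:erg}

Call a factor $Y$ of $X$ \emph{recurrent} if
\begin{equation}\label{SZ}
\fm_g\Big(1_{\Lambda_U}(g)\,\mu\Big(\bigcap_{q\in\cQ}T^{-q(g)}B\Big)\Big)>0
\end{equation}
for all $k\ge1$, all means $\fm$ on $\Gamma^k$, all bounded identity neighbourhoods $U\subset(G^*)^k$, all finite sets $\cQ\subset\cP_k$, and all $B\in Y$ of positive measure.

\begin{proposition}\label{Prop_lift}
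A primitive factor over a recurrent factor is recurrent.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{Thm_MainErg} assuming Proposition \ref{Prop_lift}]
The trivial factor is recurrent. We check that the join of a chain of recurrent factors is recurrent. Let $B$ lie in the join and have positive measure. For some member $Y$ of the chain, the set $B'=\{\bE_Y1_B>1-1/(2|\cQ|)\}$ has positive measure. A union bound in the fibres gives
\[
\mu\Big(\bigcap_{q\in\cQ}T^{-q(g)}B\Big)\ge\frac12\,\mu\Big(\bigcap_{q\in\cQ}T^{-q(g)}B'\Big),
\]
so \eqref{SZ} holds for $B$.

By Zorn's lemma there is a maximal recurrent factor, and by Proposition \ref{Prop_lift} it equals $X$. Now take $k=1$ and $\cQ=\{0,p_1,\ldots,p_r\}$ in \eqref{SZ}, and apply Lemma \ref{Lemma_synd}.
\end{proof}

\subsection{Proof of Proposition \ref{Prop_lift}}

Let $Y$ be recurrent and let $Z=Z_L$ be primitive over $Y$. Fix $k,\fm,U,\cQ$ and a set $B\in Z$ of positive measure, and put $f=1_B$. Enlarging $\cQ$, we may assume that
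\[
\cQ=\{q_i+\kappa:0\le i\le s,\ \kappa\in\cK\},
\]
where $q_0=0,q_1,\ldots,q_s$ are pairwise incongruent, and $\cK\ni0$ is a finite set of polynomials congruent to $0$.

For $\lambda\in\Gamma^k$, set $f_\lambda=\prod_{\kappa\in\cK}T^{\kappa(\lambda)}f$. These functions form a bounded set which is precompact over $Y$. By Proposition \ref{Prop_mix}, the measure of $\bigcap_{q\in\cQ}T^{-q(\lambda)}B$ differs by a null function from
\[
b(\lambda)=\int\prod_{i=0}^sT^{q_i(\lambda)}\bE_Yf_\lambda\,d\mu.
\]
It is thus enough to prove that $\fm(b1_{\Lambda_U})>0$.

Choose $\theta>0$ with $\mu(\{\bE_Yf\ge\theta\})\ge\theta$, and then $\eps\in(0,\theta)$ with $4|\cK|\eps^2\le\theta/2$. Let $E$ and $\varphi_1,\ldots,\varphi_n$ be given by Lemma \ref{Lemma_compact}(iv) for $f$ and $\eps$. After intersecting $E$ with $\{\bE_Yf\ge\theta\}$, we have $\mu(E)>0$ and $\bE_Yf\ge\theta$ on $E$.

We apply Theorem \ref{Thm_PHJ} in a group of polynomials. Regard the elements of $\bigcup_m\cP_{km}$ as functions of variables $g_1,g_2,\ldots\in G^k$. Let $P'$ be the group of pairs $(\omega,\omega')$ of such functions with $\omega'\equiv0$. Let $P$ be the free abelian group with basis $e_1,e_2,\ldots$, and consider the polynomial maps
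\[
\sum_ln_le_l\mapsto\Big(q_i\Big(\sum_ln_lg_l\Big),\ \kappa\Big(\sum_ln_lg_l\Big)\Big),\qquad0\le i\le s,\ \kappa\in\cK.
\]
We obtain $m\ge1$ and a finite set $\Omega\subset\cP_{km}\times\cP_{km}$, with $\omega'\equiv0$ for all $(\omega,\omega')\in\Omega$. Every $n$-colouring of $\Omega$ has a monochromatic subset of the form
\begin{equation}\label{mono}
\{(\omega+q_i(g_\alpha),\ \omega'+\kappa(g_\alpha)):0\le i\le s,\ \kappa\in\cK\},
\end{equation}
with $\emptyset\ne\alpha\subset\{1,\ldots,m\}$.

Now fix $g=(g_1,\ldots,g_m)\in\Gamma^{km}$ and put
\[
E_g=\bigcap_{(\omega,\omega')\in\Omega}T^{-\omega(g)}E\cap T^{-\omega(g)-\omega'(g)}E.
\]
For almost every $x\in E_g$, Lemma \ref{Lemma_compact}(iv) lets us colour each $(\omega,\omega')\in\Omega$ by an index $j$ such that
\[
\|T^{\omega'(g)}f-\varphi_j\|_Y(\omega(g).x)<\eps.
\]
Take a monochromatic set \eqref{mono}, and write $\lambda=g_\alpha$ and $x'=(\omega(g)+\omega'(g)).x$. Comparing its members with indices $(i,\kappa)$ and $(i,0)$, we find that
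\[
\|T^{\kappa(\lambda)}f-f\|_Y(q_i(\lambda).x')<2\eps\quad\text{for all $i$ and $\kappa$}.
\]
Moreover $q_i(\lambda).x'\in E$, because $(\omega+q_i(g_\alpha),\omega')\in\Omega$. Since $f$ is an indicator function, it follows that
\[
\bE_Yf_\lambda(q_i(\lambda).x')\ge\theta-4|\cK|\eps^2\ge\theta/2\quad\text{for all }i.
\]
Summing over the possible $(\omega,\omega')$ and $\alpha$, and integrating in $x$, we arrive at
\begin{equation}\label{key}
(\theta/2)^{s+1}\mu(E_g)\le|\Omega|\sum_{\alpha\ne\emptyset}b(g_\alpha).
\end{equation}

Finally, choose $V\subset(G^*)^k$ whose $m$-fold sumset lies in $U$. Then $g_\alpha\in\Lambda_U$ whenever all $g_l$ lie in $\Lambda_V$. Multiply \eqref{key} by $\prod_l1_{\Lambda_V}(g_l)$ and apply $\fm^{\otimes m}$. The left-hand side becomes positive, because $E\in Y$ and $Y$ is recurrent. By \eqref{push}, the right-hand side is at most a constant times $\fm(b1_{\Lambda_U})$. \qed

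\section{Noetherian rings and the proof of Theorem \ref{Thm_Uniform}}\label{sec:rings}

\subsection{The chain condition}

\begin{proposition}\label{Prop_ACC}
Let $A$ be a power-finite Noetherian ring, and let $N$ and $M$ be finitely generated $A$-modules. Let $\nu_1,\ldots,\nu_r:N\ra M$ be $A$-polynomial maps vanishing at $0$, and let $\pi:M\ra H$ be a homomorphism of groups. Then $\bp=(\pi\circ\nu_i)_{i\le r}$ is Noetherian over $N$.
\end{proposition}

\begin{proof}
Let $d$ bound the degrees. Denote by $\cE=\cE_1\oplus\cdots\oplus\cE_d$ the module of formal polynomials in $d$ variables, with coefficients in $M$, of degree at most $d$ and without constant term. It is graded by degree. For a subgroup $L<H$, put
\[
\cE(L)=\{F\in\cE:\pi(F(A^d))\subset L\}.
\]

We claim that a $\bp$-subgroup $L$ is generated by the sets $\pi(F(A^d))$ with $F\in\cE(L)$. Let $q\in\cP_k$ satisfy $q(N^k)\subset L$. Choosing generators of $N$, we see that $q(N^k)=\pi(F(A^n))$ for a polynomial $F$ in some number $n$ of variables, of degree at most $d$ and without constant term. Write $F=\sum_SF_S$, where $F_S$ collects the monomials which involve exactly the variables in $S$. Only sets with $|S|\le d$ occur. By inclusion and exclusion, $F_S$ is an integer combination of polynomials obtained from $F$ by setting some variables equal to $0$. Hence $F_S\in\cE(L)$ after the variables are renamed, and the claim follows.

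The group $\cE(L)$ is stable under $F(x)\mapsto F(cx)$ for every $c\in A$. This substitution multiplies $\cE_j$ by $c^j$. So $\cE(L)$ is a submodule of $\cE$ over the subring $\mathscr A\subset A^d$ generated by the elements $(c,c^2,\ldots,c^d)$.

The ring $\mathscr A$ acts on $\cE_j$ through its image $A_j$. Since $A$ is Noetherian and finite over $A_j$, the ring $A_j$ is Noetherian by the Eakin--Nagata theorem \cite[Theorem 3.7]{Mat}, and $\cE_j$ is a finitely generated $A_j$-module. Thus $\cE$ is a Noetherian $\mathscr A$-module. For an ascending chain $(L_n)$ of $\bp$-subgroups, the chain $(\cE(L_n))$ is therefore eventually constant. By the claim, so is $(L_n)$.
\end{proof}

\subsection{Finite sets of recurrence outside an ideal}

Fix $d$ and $r$. We call a finite subset $S$ of a commutative ring $A$ a \emph{$(\delta,\delta')$-set} if the following holds. Let $p_1,\ldots,p_r$ be one-variable polynomials of degree at most $d$, without constant term, with coefficients in a countable $A$-module $M$. Let $B$ be a set of measure at least $\delta$ in an $M$-system. Then $a_B(s)\ge\delta'$ for some $s\in S$.

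\begin{lemma}\label{Lemma_avoid}
Let $A$ be a commutative Noetherian ring and let $J$ be an ideal of infinite index. For every $\delta>0$, there are $\delta'>0$ and a $(\delta,\delta')$-set contained in $A\setminus J$.
\end{lemma}

\begin{proof}
First let $A=\bZ[t]$ and $J=\ell\bZ[t]$, where $\ell$ is zero or a prime. Let $M_o=\bZ[t]^{rd}$, and let $\nu_i(s)\in M_o$ have $(s,s^2,\ldots,s^d)$ in its $i$-th block and zeros elsewhere. Every admissible family $(p_i)$ is the image of $(\nu_i)$ under a module homomorphism $M_o\ra M$. Pulling back the action, we only need to consider $(\nu_i)$.

Suppose that the lemma fails, and exhaust $A\setminus J$ by finite sets $S_n$. Then there are $M_o$-systems and sets $B_n$ of measure at least $\delta$ such that $a_{B_n}<1/n$ on $S_n$. As in \cite{BHMP}, code these by invariant measures on $\{0,1\}^{M_o}$ and pass to a weak$^*$ limit. We obtain a set $B$ of measure at least $\delta$ with $a_B=0$ outside $J$. But $(\nu_i)$ is Noetherian by Proposition \ref{Prop_ACC}. Theorem \ref{Thm_MainErg}, with $\Lambda=G=\bZ[t]$, shows that $a_B$ is positive on a syndetic set. This is impossible, as $J$ has infinite index.

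In general, the infinite module $A/J$ has a finite filtration whose quotients have the form $A/\fp$, with $\fp\supset J$ prime. So some $A/\fp$ is infinite. Let $\ell$ be its characteristic, and let $S\subset\bZ[t]\setminus\ell\bZ[t]$ be a $(\delta,\delta')$-set. The members of $S$ have only finitely many roots in the domain $A/\fp$. Choose $\tau\in A$ whose residue is not one of them. Every $A$-module is a $\bZ[t]$-module through $t\mapsto\tau$, so $\{s(\tau):s\in S\}$ is a $(\delta,\delta')$-set. It is disjoint from $\fp$, and hence from $J$.
\end{proof}

\subsection{Proof of Theorem \ref{Thm_Uniform}}

We build a rooted tree whose vertices are tuples $\sigma=(s_1,\ldots,s_n)$ of elements of $A$, each carrying a number $\delta_\sigma>0$. Let $J_\sigma$ be the ideal generated by the entries of $\sigma$. The root is the empty tuple, with $\delta_\emptyset=\delta$.

If $J_\sigma$ has finite index, then $\sigma$ is a leaf. Otherwise, Lemma \ref{Lemma_avoid} gives a $(\delta_\sigma,\delta')$-set $S_\sigma\subset A\setminus J_\sigma$. The children of $\sigma$ are the tuples $(\sigma,s)$ with $s\in S_\sigma$, and they carry the number $\delta'$.

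The ideals increase strictly along each branch. Since $A$ is Noetherian, K\"onig's lemma shows that the tree is finite. It depends only on $A,d,r$ and $\delta$. Let $m$ be its height, $\Sigma$ its set of leaves, and $c_o=\min_{\sigma\in\Sigma}\delta_\sigma$.

Now let $M$, $(p_i)$ and $B$ be as in the theorem. For $g\in N^m$, write $\sigma\cdot g=\sum_{l\le n}s_lg_l$. We claim that
\begin{equation}\label{leaves}
\sum_{\sigma\in\Sigma}a_B(\sigma\cdot g)\ge c_o\quad\text{for every }g\in N^m.
\end{equation}
The inequality $a_B(\sigma\cdot g)\ge\delta_\sigma$ holds at the root. Suppose that it holds at a vertex $\sigma$ of length $n$ which is not a leaf, and put $\lambda=\sigma\cdot g$. Apply the defining property of $S_\sigma$ to the set $B'=B\cap\bigcap_iT^{-p_i(\lambda)}B$ and the polynomials
\[
p_i'(s)=p_i(\lambda+sg_{n+1})-p_i(\lambda).
\]
For some $s\in S_\sigma$, the set $B'\cap\bigcap_iT^{-p_i'(s)}B'$ has measure at least $\delta_{(\sigma,s)}$. It is contained in $B\cap\bigcap_iT^{-p_i(\lambda+sg_{n+1})}B$. Hence the inequality holds at a child of $\sigma$, and eventually at a leaf. This proves \eqref{leaves}.

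We finish with an averaging argument in the manner of Varnavides \cite{V}. Apply a normalized invariant mean on $N^m$ to \eqref{leaves}. For some leaf $\sigma$, the mean of $g\mapsto a_B(\sigma\cdot g)$ is at least $c_o/|\Sigma|$. The homomorphism $g\mapsto\sigma\cdot g$ maps $N^m$ onto the finite-index subgroup $J_\sigma N$. Push the mean forward and average its translates over the cosets. This gives a normalized invariant mean on $N$ whose value at $a_B$ is at least
\[
c=\frac{c_o}{|\Sigma|\,\max_{\sigma\in\Sigma}[N:J_\sigma N]}.
\]

Zorin-Kranich \cite{ZK2}, extending work of Walsh \cite{W}, proved that multiple ergodic averages along polynomial maps from an amenable group to a nilpotent group of measure-preserving transformations converge in $L^2$ along every F\o lner sequence, to a limit which does not depend on the sequence. In particular, the F\o lner averages of $a_B$ have a common limit. Every normalized invariant mean then takes this value at $a_B$, so the limit is at least $c$. \qed

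\section{Proofs of the combinatorial theorems}\label{sec:comb}

Let $P_o\subset\Lambda\subset G$ have positive upper Banach density, and let $q\geq1$. The set $P_o-P_o-\Lambda^q$ lies in the uniformly discrete set $\Lambda^{q+2}$. We can therefore use the transverse correspondence principle \cite[Theorem 3.1]{BF}, together with \cite[Lemma 2.3]{BF}. They provide a $G$-system $(X,\mu)$, a set $B$ of positive measure and a constant $v>0$ such that
\begin{equation}\label{corr}
d^*\Big(P_o\cap\bigcap_{i=1}^r(P_o-g_i)\Big)\ge v\,\mu\Big(B\cap\bigcap_{i=1}^rT^{-g_i}B\Big)
\end{equation}
for all $g_1,\ldots,g_r\in\Lambda^q$. Here $X$ is the punctured hull of $P_o$, and $B$ is a thickening of its canonical cross-section.

\begin{proof}[Proof of Theorem \ref{Thm_MainComb}]
Combine Theorem \ref{Thm_MainErg} with \eqref{corr}, taking $g_i=p_i(\lambda)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm_Rings}]
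(a) Let $M=D^{rd}$, and let $\nu_i(x)$ have $(x,x^2,\ldots,x^d)$ in its $i$-th block and zeros elsewhere. Define $\pi:M\ra R$ by $\pi(y)=\sum_{i,j}a_{ij}y_{ij}$. Then $p_i=\pi\circ\nu_i$ on $D$. By Proposition \ref{Prop_ACC}, the family $(p_i)$ is Noetherian over $D$, so Theorem \ref{Thm_MainComb} applies.

(b) Write $\Lambda=\Lambda_W$. The group $R$ acts by translation on the compact group $\Theta=(R\times G^*)/\Gamma$. Choose an open $V$ with $V-V\subset W$, and let $O$ be the image of $\{0\}\times V$ in $\Theta$. Since $R$ is discrete, $O$ has positive Haar measure. If $O$ meets its translate by $\lambda\in R$, then $\lambda\in\Lambda$.

Apply Theorem \ref{Thm_Uniform} with $N=R$ and $M=R\oplus R$, acting on $X\times\Theta$. Use the set $B\times O$ and the $A$-polynomial maps
\[
(p_1(\lambda),0),\ \ldots,\ (p_r(\lambda),0),\ (0,\lambda).
\]
By Lemma \ref{Lemma_synd}, the resulting correlation function is bounded away from $0$ on a syndetic subset of $R$. This subset lies in $\Lambda$, and $a_B$ is bounded away from $0$ on it. Now use \eqref{corr}.
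\end{proof}

\begin{proof}[Proof of Theorems \ref{Thm_Noeth} and \ref{Thm_Finite}]
The first is Theorem \ref{Thm_Rings}(b) with $\Lambda=A=R$.

For the second, use Theorem \ref{Thm_Uniform} with $A=N=\bZ[t_1,\ldots,t_n]$. The constant $c$ then depends only on $n,d,r$ and $\delta$. View $M$ as an $A$-module through a surjection $A\ra R$, let $M$ act on itself by translation, and take $B=P_o$. The function $a_B$ factors through $R$, so its F\o lner limit is its average over $R$. This average is the proportion of pairs $(\lambda_o,\lambda)$ for which $P_o$ contains \eqref{pattern}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{B} V. Bergelson, \emph{Weakly mixing PET}, Ergodic Theory Dynam. Systems 7 (1987), 337--349.

\bibitem{BB} V. Bergelson and A. Best, \emph{On the polynomial Szemer\'edi theorem in finite commutative rings}, arXiv:2303.17928.

\bibitem{BHMP} V. Bergelson, B. Host, R. McCutcheon and F. Parreau, \emph{Aspects of uniformity in recurrence}, Colloq. Math. 84/85 (2000), 549--576.

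\bibitem{BL1} V. Bergelson and A. Leibman, \emph{Polynomial extensions of van der Waerden's and Szemer\'edi's theorems}, J. Amer. Math. Soc. 9 (1996), 725--753.

\bibitem{BL2} V. Bergelson and A. Leibman, \emph{Set-polynomials and polynomial extension of the Hales--Jewett theorem}, Ann. of Math. 150 (1999), 33--75.

\bibitem{BLM} V. Bergelson, A. Leibman and R. McCutcheon, \emph{Polynomial Szemer\'edi theorems for countable modules over integral domains and finite fields}, J. Anal. Math. 95 (2005), 243--296.

\bibitem{BM1} V. Bergelson and R. McCutcheon, \emph{Uniformity in the polynomial Szemer\'edi theorem}, in: Ergodic theory of $\bZ^d$ actions, London Math. Soc. Lecture Note Ser. 228, 1996, 273--296.

\bibitem{BM2} V. Bergelson and R. McCutcheon, \emph{An ergodic IP polynomial Szemer\'edi theorem}, Mem. Amer. Math. Soc. 146 (2000), no. 695.

\bibitem{BR} V. Bergelson and D. Robertson, \emph{Polynomial multiple recurrence over rings of integers}, arXiv:1409.7569.

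\bibitem{BF} M. Bj\"orklund and A. Fish, \emph{A Szemer\'edi type theorem for sets of positive density in approximate lattices}, arXiv:2402.17158.

\bibitem{F} H. Furstenberg, \emph{Recurrence in ergodic theory and combinatorial number theory}, Princeton University Press, 1981.

\bibitem{FK} H. Furstenberg and Y. Katznelson, \emph{An ergodic Szemer\'edi theorem for commuting transformations}, J. Anal. Math. 34 (1978), 275--291.

\bibitem{Mat} H. Matsumura, \emph{Commutative ring theory}, Cambridge University Press, 1986.

\bibitem{McC} R. McCutcheon, \emph{FVIP systems and multiple recurrence}, Israel J. Math. 146 (2005), 157--188.

\bibitem{V} P. Varnavides, \emph{On certain sets of positive density}, J. London Math. Soc. 34 (1959), 358--360.

\bibitem{W} M. Walsh, \emph{Norm convergence of nilpotent ergodic averages}, Ann. of Math. 175 (2012), 1667--1688.

\bibitem{Z} R. Zelada, \emph{Polynomial maps which are not good for nice recurrence and applications}, arXiv:2607.27582.

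\bibitem{Zi} R. J. Zimmer, \emph{Extensions of ergodic group actions}, Illinois J. Math. 20 (1976), 373--409.

\bibitem{ZK1} P. Zorin-Kranich, \emph{A nilpotent IP polynomial multiple recurrence theorem}, J. Anal. Math. 123 (2014), 183--225.

\bibitem{ZK2} P. Zorin-Kranich, \emph{Norm convergence of multiple ergodic averages on amenable groups}, J. Anal. Math. 130 (2016), 219--241.

\end{thebibliography}

\end{document}
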